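\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dD}{\mathbb{D}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Dom}{\mathsf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Weak type Meyer inequalities]{Weak type Meyer inequalities in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the endpoint $p=1$ of Meyer's inequalities for random
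variables with values in a UMD Banach space. The Gaussian Riesz
transforms of orders one and two, and the adjoint transforms of all
orders, are shown to be of weak type $(1,1)$ with constants
independent of the dimension. As a consequence the Skorokhod integral
extends continuously to $\dD^{1,1}$, and the dimension-free weak type
bound for the vector of Euclidean Riesz transforms holds in every UMD
space. The proofs combine a Banach space valued form of partial
balayage with decoupling inequalities for Gaussian chaoses and
hypercontractivity.
\end{abstract}

\maketitle

\section{Introduction}

Meyer's inequalities \cite{Mey84} compare the $L^p$-norms,
$1<p<\infty$, of the Malliavin derivative $D^kF$ and of $N^{k/2}F$,
where $-N$ is the Ornstein--Uhlenbeck operator. Their constants do not
depend on the number of Gaussian variables, which is what makes them
useful on Wiener space. Pisier \cite{Pi88} proved the first order
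inequalities for random variables with values in a UMD space $E$, and
the inequalities of higher order were proved in this generality by
Maas \cite{Ma10}. Here $D^kF$ is measured in the space $\g^k(H,E)$ of
iterated $\g$-radonifying operators.

At $p=1$ only weak type estimates can be expected. In a fixed
dimension these have been known for a long time. Fabes, Guti\'errez
and Scotto \cite{FGS94} treated the first order Riesz transforms, and
$D^kN^{-k/2}$ is of weak type $(1,1)$ precisely for $k\le 2$
\cite{FS98,GMST99}. Harboure, Torrea and Viviani \cite{HTV03} studied
the vector-valued first order transforms and their relation to the UMD
property. The constants in these results depend on the dimension, so
that they give no information on Wiener space.

In the scalar case the existence of a dimension-free bound was a
well-known question \cite[Problem 8]{Ban10}, which has been answered
only recently. Ouyang, Spector and Stockdale \cite{OSS} solved its
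Euclidean counterpart, a problem of Stein, by replacing the
Calder\'on--Zygmund decomposition with an obstacle problem. The first
order Gaussian estimate is due to Chen, Jiang, Li and Li and to
Guti\'errez and Manfredi; see \cite{GM} and the account given there. A
second order estimate was obtained by Chen, Chewi, Lu and Zhang
\cite{CCLZ}.

These results leave the endpoint of Pisier's theorem open. The
decomposition of \cite{OSS} is applied to the positive and negative
parts of a function, and it is found by minimising a quadratic energy.
Neither step has a meaning in a general Banach space. In this paper we
settle the vector-valued problem, in both directions and for all
orders. We show that for every UMD space $E$,
\begin{align}
 \|D^kF\|_{L^{1,\infty}(\Omega;\g^k(H,E))}
   &\lesssim_{E} \|N^{k/2}F\|_{L^1(\Omega;E)}, && k=1,2,
   \label{eq:direct}\\
 \|N^{k/2}F\|_{L^{1,\infty}(\Omega;E)}
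   &\lesssim_{k,E} \sum_{j=1}^k\|D^jF\|_{L^1(\Omega;\g^j(H,E))},
   && k\ge1, \label{eq:reverse}
\end{align}
with constants independent of the Hilbert space $H$. By the results
quoted above, \eqref{eq:direct} fails for $k\ge3$ even if $E=\R$.

The paper is organised as follows. Section \ref{sec:prel} contains
notation and the known results that we use. In Section
\ref{sec:balayage} we prove that the obstacle decomposition of the
scalar function $\|f\|$ dominates a decomposition of $f$ itself
(Theorem \ref{thm:balayage}). The observation is that the penalised
obstacle problem, once it has been solved, can be read as a
\emph{linear} equation with a positive resolvent. No geometric
assumption on the Banach space is needed. From this we deduce
\eqref{eq:direct} in Section \ref{sec:derivative}.

Section \ref{sec:divergence} is concerned with the divergence $\delta$.
Its main result, Theorem \ref{thm:adjoint}, states that
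\[
 \delta^k(k+N)^{-k/2}:L^1(\Omega;\g^k(H,E))\to L^{1,\infty}(\Omega;E)
\]
is bounded for every $k\geq1$. For $k\ge3$ the operator $(k+N)^{k/2}$
does not generate a positive semigroup, and the locality argument of
\cite{OSS} is not available. Instead we estimate the bad part of the
decomposition away from its support. A decoupling inequality controls
the kernel in terms of the $\g^k$-norm, and the loss caused by
H\"older's inequality is recovered by hypercontractivity. We then
obtain \eqref{eq:reverse}, the continuity of iterated Skorokhod
integrals on $\dD^{m,1}$, and a Lusin type approximation theorem.

In Section \ref{sec:euclid} we transfer these estimates to $\R^n$,
thereby extending the theorem of \cite{OSS} to UMD spaces. We also show
that each of \eqref{eq:direct} and \eqref{eq:reverse}, with $k=1$,
characterises the UMD property.

\section{Preliminaries}\label{sec:prel}

All Banach spaces are real. We write $\|f\|_p$ for Lebesgue--Bochner
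norms, and
\[
 \|f\|_{1,\infty}:=\sup_{s>0}\,s\,\mu(\|f\|>s)
\]
for a vector-valued function on a space with measure $\mu$. Constants
implicit in $\lesssim$ depend only on the parameters shown as
subscripts.

\subsection{Derivatives, divergences and $\g$-norms}

Let $W$ be an isonormal Gaussian process over a separable Hilbert space
$H$, defined on $(\Omega,\P)$ and generating its $\sigma$-field. Let
$E$ be a Banach space. For orthonormal vectors $e_i\in H$ and a finite
sum $\xi=\sum e_{i_1}\ot\cdots\ot e_{i_k}\ot\xi_{i_1\ldots i_k}$ in the
algebraic tensor product $H^{\ot k}\ot E$, put
\[
 \|\xi\|_{\g^k(H,E)}^2:=\E\Big\|\sum_{i_1,\ldots,i_k}
   \g^{(1)}_{i_1}\cdots\g^{(k)}_{i_k}\,\xi_{i_1\ldots i_k}\Big\|_E^2,
\]
where the $\g_i^{(j)}$ are independent standard Gaussian variables. The
completion is denoted by $\g^k(H,E)$, and $\g^0(H,E):=E$. Tensors will
always carry this norm. If $\eta$ is a tensor with coefficients in
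$E^*$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:trace}
 [\xi,\eta]:=\sum\ip{\xi_{i_1\ldots i_k},\eta_{i_1\ldots i_k}}
 \le\|\xi\|_{\g^k(H,E)}\|\eta\|_{\g^k(H,E^*)}.
\end{equation}

Let $\calP_k(E)$ be the space of polynomials in finitely many variables
$W(h)$ with coefficients in $H^{\ot k}\ot E$, and let
$\calP(E):=\calP_0(E)$. The Sobolev space $\dD^{m,p}(\g^k(H,E))$ is the
closure of $\calP_k(E)$ in the norm $\sum_{j=0}^m\|D^j\cdot\|_p$.

A polynomial involves only finitely many vectors of $H$ and of $E$. In
proving an inequality for polynomials we therefore assume that
$H=\Omega=\R^n$, that $\P$ is the standard Gaussian measure, and that
all functions take values in the spaces
\[
 X_k:=(\R^n)^{\ot k}\ot E_0,
\]
where $E_0\subset E$ is finite-dimensional. No constant will depend on
$n$ or $E_0$. In this setting our operators are finite matrices of
scalar operators, and inequalities for polynomials extend by density to
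their natural domains.

With $\delta_i:=x_i-\partial_i$ we have
\[
 D^kF=(\partial_{i_1}\cdots\partial_{i_k}F)_{i_1,\ldots,i_k},\qquad
 \delta^ku=\sum\delta_{i_1}\cdots\delta_{i_k}u_{i_1\ldots i_k},\qquad
 N=\sum_i\delta_i\partial_i .
\]
Thus $\E\ip{\delta^ku,G}=\E[u,D^kG]$, and $N=\sum_j jJ_j$, where $J_j$
is the projection onto the $j$-th chaos. Negative powers of $N$ are
defined to vanish on constants. We shall use the standard identities
(see \cite{Nu06})
\begin{equation}\label{eq:identities}
\begin{aligned}
 N\delta^k&=\delta^k(k+N), &\qquad D^kN&=(k+N)D^k,\\
 \delta^kD^k&=N(N-1)\cdots(N-k+1), &
 J_jF&=\tfrac1{j!}\,\delta^j(\E D^jF).
\end{aligned}
\end{equation}
The semigroup $P_t=e^{-tN}$ is given by Mehler's formula
\[
 P_tf(y)=\int_{\R^n} f\big(e^{-t}y+\sqrt{1-e^{-2t}}\,z\big)\,d\P(z).
\]

\subsection{Decoupling and Meyer's inequalities}

For a deterministic tensor $\xi\in H^{\ot k}\ot E$ we write
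$I_k\xi:=\delta^k\xi$. This is an $E$-valued Gaussian chaos of order
$k$. It depends only on the symmetrisation of $\xi$, whose norm is at
most that of $\xi$. The next result is therefore one half of the Banach
space valued Wiener--It\^o isomorphism \cite[Theorem 3.2]{Ma10}, which
rests on the decoupling inequality for symmetric chaoses
\cite[Theorem 4.2.7]{dlPG99}.

\begin{thm}\label{thm:decoupling}
Let $E$ be a Banach space, $k\ge1$ and $1\le p<\infty$. Then
\[
 \|I_k\xi\|_p\lesssim_{k,p}\|\xi\|_{\g^k(H,E)},\qquad
 \xi\in H^{\ot k}\ot E .
\]
\end{thm}

In the proofs of \eqref{eq:direct} and \eqref{eq:reverse}, the UMD
property enters only through the following theorem; see \cite{Pi88} for
$k=1$ and \cite[Theorem 6.8]{Ma10} for general $k$.

\begin{thm}[Meyer's inequalities]\label{thm:meyer}
Let $E$ be a UMD space, $k\ge1$ and $1<p<\infty$. There is a constant
$M_{k,p}(E)\geq 1$, independent of $H$, such that
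\[
 \|D^kF\|_p\le M_{k,p}(E)\,\|N^{k/2}F\|_p,\qquad F\in\calP(E).
\]
\end{thm}

We denote the Riesz transforms and their formal adjoints by
\[
 R_k:=D^kN^{-k/2},\qquad
 S_k:=N^{-k/2}\delta^k=\delta^k(k+N)^{-k/2}.
\]
The dual of a UMD space is a UMD space. Hence \eqref{eq:trace} and
Theorem \ref{thm:meyer} imply that
\begin{equation}\label{eq:Sk}
 \|S_kf\|_p\le M_{k,p'}(E^*)\,\|f\|_p,\qquad f\in\calP_k(E),\quad
 \tfrac1p+\tfrac1{p'}=1 .
\end{equation}

Finally we need two scalar results. The first is a case of Nelson's
hypercontractivity theorem \cite{Ne73},
\begin{equation}\label{eq:nelson}
 \|P_tf\|_3\le\|f\|_2\qquad\text{if } e^{-2t}\le\tfrac12 ,
\end{equation}
and the second is Stein's maximal inequality \cite[Chapter III]{St70},
\begin{equation}\label{eq:stein}
 \Big\|\sup_{t>0}|P_tf|\Big\|_2\lesssim\|f\|_2 .
\end{equation}

\section{Partial balayage in Banach spaces}\label{sec:balayage}

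In this section $(\Omega,\P)$ may be any probability space. Let
$\kappa>0$. We call an operator $A$ in $L^2(\Omega)$
\emph{$\kappa$-admissible} if $-A$ generates a $C_0$-semigroup of
positive operators such that
\[
 \|e^{-tA}f\|_p\le e^{-\kappa t}\|f\|_p,\qquad
 f\in L^2(\Omega),\quad t\ge0,\quad p=1,2 .
\]
In that case, for every $a\ge0$ the resolvent $(a+A)^{-1}$ is positive
and has norm at most $(a+\kappa)^{-1}$ with respect to both
$\|\cdot\|_1$ and $\|\cdot\|_2$. By subordination, for $0<\sigma\le1$
the operator $\kappa+N^\sigma$ is $\kappa$-admissible and
$(k+N)^\sigma$ is $k^\sigma$-admissible.

If $U$ is a positive operator on $L^2(\Omega)$ and $X$ is a
finite-dimensional normed space, then testing against a countable
norming set shows that
\begin{equation}\label{eq:positive}
 \|Uf\|_X\le U(\|f\|_X)\quad\text{a.e.},\qquad f\in L^2(\Omega;X).
\end{equation}

Part (1) of the next theorem is a version of the scalar decomposition
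of \cite{OSS,GM}. We prove it by the classical method of penalisation
(compare \cite{BS73}), since this is the construction that yields
part (2).

\begin{thm}\label{thm:balayage}
Let $A$ be $\kappa$-admissible, let $0\le\varphi\in L^2(\Omega)$ and let
$\lambda>0$. There exist non-negative functions $h\in L^2(\Omega)$ and
$v\in\Dom(A)$ with the following properties.
\begin{enumerate}
\item We have $\varphi=h+Av$ and
\[
 h\le\lambda,\qquad \|h\|_1+\kappa\|v\|_1\le\|\varphi\|_1,\qquad
 \lambda\,\P(v>0)\le\|\varphi\|_1 .
\]
\item Let $X$ be a finite-dimensional normed space and let
$f\in L^2(\Omega;X)$ satisfy $\|f\|_X\le\varphi$ a.e. Then there exist
$g\in L^2(\Omega;X)$ and $u\in\Dom(A)\ot X$ such that
\[
 f=g+Au,\qquad \|g\|_X\le h,\qquad \|u\|_X\le v\quad\text{a.e.}
\]
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: the penalised equation.} For $\eps>0$ and $r\ge0$ put
$\beta_\eps(r):=\lambda\min\{r/\eps,1\}$. If $a\ge\lambda/\eps$, the
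function $r\mapsto ar-\beta_\eps(r)$ is non-negative, non-decreasing and
$a$-Lipschitz on $[0,\infty)$. Hence
\[
 \Phi_{\eps,a}(w):=(a+A)^{-1}\big(\varphi+aw-\beta_\eps(w)\big)
\]
is an order preserving map of the positive cone of $L^2(\Omega)$ into
itself, with Lipschitz constant at most $a/(a+\kappa)<1$. Its fixed
point $v_\eps$ is the unique non-negative solution in $\Dom(A)$ of
\[
 Av_\eps+h_\eps=\varphi,\qquad h_\eps:=\beta_\eps(v_\eps).
\]
In particular $v_\eps$ does not depend on $a$. If $\eps'<\eps$ and
$a\ge\lambda/\eps'$, then $\Phi_{\eps',a}\le\Phi_{\eps,a}$. Iterating
both maps, starting from $0$, we find that $v_{\eps'}\le v_\eps$.
Taking $L^1$-norms in the fixed point equation gives
\[
 (a+\kappa)\|v_\eps\|_1\le\|\varphi\|_1+a\|v_\eps\|_1-\|h_\eps\|_1,
\]
that is,
\begin{equation}\label{eq:mass}
 \|h_\eps\|_1+\kappa\|v_\eps\|_1\le\|\varphi\|_1 .
\end{equation}

\emph{Step 2: proof of (1).} Let $\eps\downarrow0$ along a sequence.
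Then $v_\eps$ decreases to some $v\ge0$, a.e.\ and in $L^2(\Omega)$.
Since $0\le h_\eps\le\lambda$, we may pass to a subsequence along which
$h_\eps$ converges weakly in $L^2(\Omega)$ to a function $h$ with
$0\le h\le\lambda$. From $v_\eps=A^{-1}(\varphi-h_\eps)$ we obtain
$v=A^{-1}(\varphi-h)$, and \eqref{eq:mass} passes to the limit. On the
set $\{v\ge\eps\}$ we have $v_\eps\ge\eps$ and thus $h_\eps=\lambda$.
By \eqref{eq:mass} it follows that
$\lambda\,\P(v\ge\eps)\le\|\varphi\|_1$, and we let $\eps\downarrow0$.

\emph{Step 3: proof of (2).} Define the potential
\[
 q_\eps:=\frac{\lambda}{\max\{v_\eps,\eps\}} .
\]
With $a:=\lambda/\eps$ we have $0\le q_\eps\le a$ and
$h_\eps=q_\eps v_\eps$, so that $(A+q_\eps)v_\eps=\varphi$. The linear
operator $A+q_\eps$ is invertible, and its inverse is the norm
convergent series of positive operators
\[
 U_\eps:=\sum_{j\ge0}\big((a+A)^{-1}(a-q_\eps)\big)^j(a+A)^{-1}.
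\]
Put $u_\eps:=U_\eps f$ and $g_\eps:=q_\eps u_\eps$. Then
$f=g_\eps+Au_\eps$, and \eqref{eq:positive} gives
\[
 \|u_\eps\|_X\le U_\eps\varphi=v_\eps,\qquad
 \|g_\eps\|_X\le q_\eps v_\eps=h_\eps .
\]
Along a further subsequence $g_\eps$ converges weakly in
$L^2(\Omega;X)$ to some $g$. Then $u_\eps=A^{-1}(f-g_\eps)$ converges
weakly to $u:=A^{-1}(f-g)$. The set of pairs $(w,r)$ with
$\|w\|_X\le r$ a.e.\ is closed and convex in
$L^2(\Omega;X)\times L^2(\Omega)$, hence weakly closed. It therefore
contains $(g,h)$ and $(u,v)$.
\end{proof}

We shall always take $\varphi=\|f\|_X$. In that case
\begin{equation}\label{eq:good}
 \|g\|_p^p\le\lambda^{p-1}\|f\|_1,\qquad 1\le p<\infty .
\end{equation}

\begin{rem}
The construction is related to the filling scheme of Chacon and
Ornstein \cite{CO60} and Rost \cite{Ro71}. Particles start with density
$\varphi$ and are stopped at rate $q_\eps$. Then $h_\eps$ is the
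density of the stopped particles and $v_\eps$ is their occupation
density. In Step 3 a particle starting at $x$ carries the vector
$f(x)/\varphi(x)$, which has no influence on its motion.
\end{rem}

\section{The Malliavin derivative}\label{sec:derivative}

With Theorem \ref{thm:balayage} at hand, the locality argument of
\cite{OSS} applies to vector-valued functions. Recall that the weak
gradient of a function in $W^{1,1}_{\rm loc}(\R^n)$ vanishes a.e.\ on
the zero set of the function. We have
$\Dom(N^{k/2})\subset W^{k,2}_{\rm loc}(\R^n)$, and on this domain $D^k$
is the weak derivative of order $k$. Applying the quoted fact to the
coordinates of $u$, and then to those of $Du$, we obtain
\begin{equation}\label{eq:local}
 D^ku=0\ \text{ a.e.\ on }\{u=0\},\qquad
 u\in\Dom(N^{k/2})\ot X,\quad k=1,2,
\end{equation}
for every finite-dimensional space $X$.

\begin{thm}\label{thm:direct}
Let $E$ be a UMD space and let $k\in\{1,2\}$. Then
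\[
 \|D^kF\|_{1,\infty}\le 4M_{k,2}(E)\,\|N^{k/2}F\|_1,\qquad F\in\calP(E).
\]
Consequently $R_k$ extends to a bounded operator from $L^1(\Omega;E)$
into $L^{1,\infty}(\Omega;\g^k(H,E))$.
\end{thm}

\begin{proof}
Write $M:=M_{k,2}(E)$ and fix $s,\kappa>0$. We apply Theorem
\ref{thm:balayage} with
\[
 A:=\kappa+N^{k/2},\qquad f:=AF,\qquad \lambda:=s/(2M).
\]
This gives $F=A^{-1}g+u$, and by \eqref{eq:local} we have
$D^kF=D^kA^{-1}g$ a.e.\ on $\{v=0\}$. By \eqref{eq:positive} the
operator $\kappa A^{-1}$ is a contraction on $L^2(\Omega;E_0)$. Theorem
\ref{thm:meyer} therefore yields
\[
 \|D^kA^{-1}g\|_2\le M\|g-\kappa A^{-1}g\|_2\le2M\|g\|_2 .
\]
Using Chebyshev's inequality and \eqref{eq:good} we obtain
\[
 \P(\|D^kF\|>s)\le\P(v>0)+\frac{4M^2}{s^2}\|g\|_2^2
 \le\Big(\frac1\lambda+\frac{4M^2\lambda}{s^2}\Big)\|f\|_1
 =\frac{4M}{s}\|f\|_1 .
\]
Letting $\kappa\downarrow0$ proves the inequality. For the last
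assertion we take $F=N^{-k/2}G$ with $G\in\calP(E)$, note that
$\|N^{k/2}F\|_1=\|G-\E G\|_1\le2\|G\|_1$, and use the density of
$\calP(E)$ in $L^1(\Omega;E)$.
\end{proof}

\section{The divergence and its consequences}\label{sec:divergence}

We now turn to the operators $S_k$, for arbitrary $k\ge1$. They are
superpositions of the operators
\[
 K_t:=\delta^ke^{-t(k+N)}=P_t\,\delta^k,\qquad t>0,
\]
each of which is bounded from $L^2(\Omega;X_k)$ into
$L^2(\Omega;E_0)$. As in the method of Duong and McIntosh \cite{DM99},
we shall estimate these in $L^1$ outside an exceptional set. The first
lemma takes the place of a pointwise kernel bound, and it holds in every
Banach space.

\begin{lem}\label{lem:kernel}
For all $t>0$, $u\in L^2(\Omega;X_k)$ and Borel sets $B\subset\R^n$,
\[
 \E\big(\one_B\|K_tu\|\big)\lesssim_k
 t^{-k/2}\,\E\big(\|u\|\,(P_t\one_B)^{2/3}\big).
\]
\end{lem}

\begin{proof}
Both sides are continuous in $u$, so we may assume that $u$ is a
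polynomial. Write $x_t(y,z):=e^{-t}y+\sqrt{1-e^{-2t}}\,z$, and let $G$
be a polynomial with values in $E_0^*$. A derivative of $G(x_t(y,z))$
with respect to $y_i$ equals $(e^{2t}-1)^{-1/2}$ times the derivative
with respect to $z_i$. Integrating by parts $k$ times in $z$, we find
for $\xi\in X_k$ that
\[
 [\xi,D^kP_tG(y)]=(e^{2t}-1)^{-k/2}
   \int\ip{(I_k\xi)(z),G(x_t(y,z))}\,d\P(z).
\]
We take $\xi=u(y)$ and integrate over $y$. Since
$\E\ip{K_tu,G}=\E[u,D^kP_tG]$, this gives
\[
 \E\ip{K_tu,G}=(e^{2t}-1)^{-k/2}
  \iint\ip{\big(I_k(u(y))\big)(z),G(x_t(y,z))}\,d\P(z)\,d\P(y).
\]
By continuity the identity holds for all $G\in L^2(\Omega;E_0^*)$.
Suppose that $\|G\|\le\one_B$. By H\"older's inequality and Theorem
\ref{thm:decoupling}, the modulus of the inner integral is at most
\[
 \|I_k(u(y))\|_3\,\big(P_t\one_B(y)\big)^{2/3}
 \lesssim_k\|u(y)\|\,\big(P_t\one_B(y)\big)^{2/3}.
\]
It remains to take the supremum over all such $G$ and to use
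$e^{2t}-1\ge2t$.
\end{proof}

The exponent $2/3$ is removed by the following consequence of local
hypercontractivity (for which see \cite{BBG12}).

\begin{lem}\label{lem:hyper}
Let $t>0$, and let $B,C\subset\R^n$ be Borel sets such that
$P_t\one_C\ge\frac12$ on $B$. Then
\[
 (P_t\one_B)^{2/3}\le4P_{2t}\one_C\quad\text{on }\R^n .
\]
\end{lem}

\begin{proof}
Fix $y\in\R^n$, put $\rho:=e^{-t}$, and let
$\eta(z):=\one_C(\rho^2y+\sqrt{1-\rho^4}\,z)$. Then
$\|\eta\|_2^2=P_{2t}\one_C(y)$. Define $\tau>0$ by
$e^{-2\tau}=\rho^2/(1+\rho^2)$, and note that $e^{-2\tau}\le\frac12$.
Mehler's formula shows that
\[
 (P_t\one_C)\big(\rho y+\sqrt{1-\rho^2}\,z\big)=P_\tau\eta(z),
 \qquad z\in\R^n .
\]
Since $\one_B\le8(P_t\one_C)^3$, it follows from \eqref{eq:nelson} that
\[
 P_t\one_B(y)\le8\|P_\tau\eta\|_3^3\le8\|\eta\|_2^3
 =8\big(P_{2t}\one_C(y)\big)^{3/2}. \qedhere
\]
\end{proof}

We can now prove the main result of this section.

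\begin{thm}\label{thm:adjoint}
Let $E$ be a UMD space and let $k\ge1$. Then
\[
 \|S_kf\|_{1,\infty}\lesssim_k M_{k,2}(E^*)\,\|f\|_1,
 \qquad f\in\calP_k(E).
\]
Consequently $S_k$ extends to a bounded operator from
$L^1(\Omega;\g^k(H,E))$ into $L^{1,\infty}(\Omega;E)$.
\end{thm}

\begin{proof}
Write $M:=M_{k,2}(E^*)$ and fix $s>0$. We apply Theorem
\ref{thm:balayage} with
\[
 A:=(k+N)^{1/4},\qquad X:=X_k,\qquad \varphi:=\|f\|_X,\qquad
 \lambda:=s/M,
\]
and obtain $\varphi=h+Av$ and $f=g+Au$. Put
\[
 C:=\{v=0\},\qquad
 B:=\Big\{\sup_{t>0}P_t\one_{\{v>0\}}\le\tfrac12\Big\}.
\]
By \eqref{eq:stein},
\begin{equation}\label{eq:exceptional}
 \P(\Omega\setminus B)\lesssim\P(v>0)\le\|f\|_1/\lambda .
\end{equation}

\emph{Step 1.} We claim that
\begin{equation}\label{eq:flux}
 \int_0^\infty\E(v\,P_t\one_C)\,\frac{dt}{t^{5/4}}\lesssim_k\|f\|_1 .
\end{equation}
There is a numerical constant $c>0$ such that
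$r^{1/4}=c\int_0^\infty(1-e^{-tr})t^{-5/4}\,dt$ for all $r>0$. Since
$v\in\Dom(A)$, the spectral theorem gives
\[
 Av=\lim_{\eps\downarrow0}\,c\int_\eps^\infty
   (v-e^{-kt}P_tv)\,\frac{dt}{t^{5/4}}\quad\text{in }L^2(\Omega).
\]
We integrate this identity over $C$, where $v$ vanishes. By the symmetry
of $P_t$ and monotone convergence,
\[
 c\int_0^\infty e^{-kt}\,\E(v\,P_t\one_C)\,\frac{dt}{t^{5/4}}
 =-\E(\one_CAv)=\E\big(\one_C(h-\varphi)\big)\le\|h\|_1\le\|f\|_1 .
\]
This bounds the part of the integral in \eqref{eq:flux} where $t\le1$.
The remaining part is at most $4\|v\|_1\le4\|f\|_1$, since $A$ is
$k^{1/4}$-admissible.

\emph{Step 2.} Next we show that
\begin{equation}\label{eq:bad}
 \E\big(\one_B\|S_kAu\|\big)\lesssim_k\|f\|_1 .
\end{equation}
Let $b:=\frac k2-\frac14>0$ and
$m_\eps(r):=\Gamma(b)^{-1}\int_{\eps r}^\infty t^{b-1}e^{-t}\,dt$. Then
\[
 \frac1{\Gamma(b)}\int_\eps^\infty t^{b-1}K_tu\,dt
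 =\delta^k(k+N)^{-b}m_\eps(k+N)u=S_k\,m_\eps(k+N)Au .
\]
We have $0\le m_\eps\le1$ and $m_\eps\to1$ pointwise as
$\eps\downarrow0$. Hence the right-hand side converges to $S_kAu$ in
$L^2(\Omega;E_0)$, and
\[
 \E\big(\one_B\|S_kAu\|\big)\le\frac1{\Gamma(b)}
 \int_0^\infty t^{b-1}\,\E\big(\one_B\|K_tu\|\big)\,dt .
\]
For every $t>0$ we have $P_t\one_C\ge\frac12$ on $B$. Lemmas
\ref{lem:kernel} and \ref{lem:hyper} and the bound $\|u\|\le v$ thus
give
\[
 \E\big(\one_B\|K_tu\|\big)\lesssim_k t^{-k/2}\,\E(v\,P_{2t}\one_C).
\]
As $b-1-\frac k2=-\frac54$, the estimate \eqref{eq:bad} follows from
\eqref{eq:flux}.

\emph{Step 3.} Combining \eqref{eq:Sk}, \eqref{eq:good},
\eqref{eq:exceptional} and \eqref{eq:bad}, we conclude that
\begin{align*}
 \P(\|S_kf\|>s)
 &\le\P(\Omega\setminus B)+\frac4{s^2}\|S_kg\|_2^2
      +\frac2s\,\E\big(\one_B\|S_kAu\|\big)\\
 &\lesssim_k\Big(\frac1\lambda+\frac{M^2\lambda}{s^2}+\frac1s\Big)\|f\|_1
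 \le\frac{3M}s\|f\|_1 . \qedhere
\end{align*}
\end{proof}

To draw consequences from this theorem we have to keep in mind that
operators of weak type $(1,1)$ cannot be composed. All auxiliary
multipliers must therefore act before $S_k$, and they must be bounded on
$L^1$. For $l\ge1$ and $m\ge0$ put
\[
 Q_{l,m}:=\prod_{j=1}^l(l+m+N)(j+N)^{-1}
 =\prod_{j=1}^l\big(I+(l+m-j)(j+N)^{-1}\big).
\]
By \eqref{eq:positive}, this operator has norm at most $(l+m)^l/l!$ on
$L^1(\Omega;X)$ for every finite-dimensional normed space $X$. Let
$u\in\calP_m(E)$. Checking on each chaos by means of
\eqref{eq:identities}, we see that
\[
 u-\sum_{j<l}J_ju=\delta^l\prod_{j=1}^l(j+N)^{-1}D^lu .
\]
Applying $N^{(l-m)/2}\delta^m$ and using \eqref{eq:identities} again, we
obtain for $l\ge m$,
\begin{equation}\label{eq:representation}
 N^{\frac{l-m}2}\delta^mu=S_{l+m}Q_{l,m}D^lu
 +\sum_{j<l}\frac{(m+j)^{\frac{l-m}2}}{j!}\,I_{m+j}(\E D^ju).
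\end{equation}

\begin{thm}\label{thm:reverse}
Let $E$ be a UMD space and let $k\ge1$. Then
\[
 \|N^{k/2}F\|_{1,\infty}\lesssim_{k,E}\sum_{j=1}^k\|D^jF\|_1,
 \qquad F\in\calP(E).
\]
\end{thm}

\begin{proof}
We use \eqref{eq:representation} with $l=k$, $m=0$ and $u=F$. By Theorem
\ref{thm:adjoint},
\[
 \|S_kQ_{k,0}D^kF\|_{1,\infty}\lesssim_{k,E}\|D^kF\|_1 .
\]
In the sum the term with $j=0$ vanishes, and for $j\ge1$ Theorem
\ref{thm:decoupling} gives
$\|I_j(\E D^jF)\|_1\lesssim_j\|\E D^jF\|\le\|D^jF\|_1$.
\end{proof}

The next result is the endpoint of the continuity of the Skorokhod
integral on $\dD^{1,p}$, $1<p<\infty$, which was proved for UMD spaces
in \cite[Proposition 6.9]{Ma10}.

\begin{thm}\label{thm:skorokhod}
Let $E$ be a UMD space and let $m\ge1$. The iterated divergence extends
uniquely from $\calP_m(E)$ to a bounded operator
\[
 \delta^m:\dD^{m,1}(\g^m(H,E))\to L^{1,\infty}(\Omega;E).
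\]
\end{thm}

\begin{proof}
We use \eqref{eq:representation} with $l=m$. Applying Theorem
\ref{thm:adjoint} to $S_{2m}$, and Theorem \ref{thm:decoupling} to the
remaining terms, we find that
\[
 \|\delta^mu\|_{1,\infty}\lesssim_{m,E}\sum_{j=0}^m\|D^ju\|_1,
 \qquad u\in\calP_m(E).
\]
The result follows by density and the completeness of
$L^{1,\infty}(\Omega;E)$.
\end{proof}

Applied to a derivative, Theorem \ref{thm:balayage} also gives an
approximation result of Lusin type.

\begin{prop}\label{prop:lusin}
Let $E$ be a UMD space, let $F\in\dD^{1,1}(E)$ and let $\lambda>0$.
There exists $G\in\bigcap_{1<p<\infty}\dD^{1,p}(E)$ such that
\[
 \P(F\ne G)\le\frac4\lambda\|DF\|_1,\qquad
 \|DG\|_p^p\lesssim_{p,E}\lambda^{p-1}\|DF\|_1,\quad 1<p<\infty .
\]
\end{prop}

\begin{proof}
First let $F$ be a polynomial. Theorem \ref{thm:balayage} with $A=1+N$
gives $DF=g+(1+N)u$. Since $F-\E F=\delta(1+N)^{-1}DF$, we have
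\[
 F=G+\delta u,\qquad G:=\E F+\delta(1+N)^{-1}g .
\]
By \eqref{eq:local}, $\delta u=\sum_i(x_iu_i-\partial_iu_i)$ vanishes
a.e.\ on $\{v=0\}$, so that $\P(F\ne G)\le\|DF\|_1/\lambda$. Moreover,
$G-\E F=S_1(1+N)^{-1/2}g$ and $DG=R_1S_1g$. Approximating the bounded
function $g$ by polynomials, we infer from Theorem \ref{thm:meyer},
\eqref{eq:Sk} and \eqref{eq:good} that $G\in\dD^{1,p}(E)$ and
\[
 \|G-\E F\|_p^p+\|DG\|_p^p\lesssim_{p,E}\lambda^{p-1}\|DF\|_1 .
\]

In general we may assume that $a:=\|DF\|_1>0$, since otherwise $F$ is
constant. Write $F=\sum_{j\ge0}F_j$ with polynomials $F_j$ such that
$\sum_j\|F_j\|_1<\infty$ and $\|DF_j\|_1\le2a4^{-j}$. Let $G_j$ be
obtained from $F_j$ as above, at the level $2^{-j}\lambda$. Then
$\sum_j\P(F_j\ne G_j)\le4a/\lambda$. The series $G:=\sum_jG_j$ converges
absolutely in every $\dD^{1,p}(E)$ and has the required properties.
\end{proof}

\section{Euclidean Riesz transforms and the UMD property}
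\label{sec:euclid}

We pass from Gaussian to Lebesgue measure by way of the torus
$\T^n=(\R/2\pi\Z)^n$. The first step is a dilation argument, of the kind
used for instance in \cite{HI}, and the second is the periodisation
argument of de Leeuw \cite{dL65}. In both lemmas $E$ is an arbitrary
Banach space, $n,k\ge1$ are fixed, and the tensor $\nabla^k\psi$ of
partial derivatives is measured in $\g^k(\R^n,E)$.

\begin{lem}\label{lem:torus}
Suppose that \eqref{eq:direct}, respectively \eqref{eq:reverse}, holds
with constant $K$ for all $E$-valued polynomials on $\R^n$. Then every
$E$-valued trigonometric polynomial $\psi$ on $\T^n$ satisfies
\begin{align}
 \|\nabla^k\psi\|_{1,\infty}&\le K\|(-\Delta)^{k/2}\psi\|_1,
 \label{eq:torusdirect}
\intertext{respectively}
 \|(-\Delta)^{k/2}\psi\|_{1,\infty}&\le K\|\nabla^k\psi\|_1 .
 \label{eq:torusreverse}
\end{align}
\end{lem}

\begin{proof}
Put $F_r(x):=\psi(rx)$ for $r\ge1$. The chaos expansion of $F_r$
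converges in $\dD^{j,2}(E)$ for every $j$, so the assumed inequality
holds for $F_r$. Clearly $D^jF_r=r^j(\nabla^j\psi)(r\,\cdot)$.

For $l\in\Z^n$ and $\chi(x):=e^{irl\cdot x}$, the generating function of
the Hermite polynomials gives $\|J_j\chi\|_2^2=e^{-\theta}\theta^j/j!$
with $\theta=r^2|l|^2$. If $Y$ is a Poisson variable with mean $\theta$,
it follows that
\[
 \|r^{-k}N^{k/2}\chi-|l|^k\chi\|_2^2
 =\E\big((Y/r^2)^{k/2}-|l|^k\big)^2\to0,\qquad r\to\infty .
\]
Hence $r^{-k}N^{k/2}F_r-((-\Delta)^{k/2}\psi)(r\,\cdot)\to0$ in
$L^2(\Omega;E)$. Under $\P$, the law of $rx$ modulo $2\pi$ converges
weakly to the normalised Haar measure on $\T^n$, and
$\|\cdot\|_{1,\infty}$ is lower semicontinuous with respect to
convergence in law. We now divide the inequality for $F_r$ by $r^k$ and
let $r\to\infty$. The terms with $j<k$ in \eqref{eq:reverse} disappear
in the limit.
\end{proof}

Let $\mathcal S_c$ denote the space of real Schwartz functions on $\R^n$
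whose Fourier transform has compact support. The space
$\mathcal S_c\ot E$ is dense in $L^1(\R^n;E)$.

\begin{lem}\label{lem:euclid}
If \eqref{eq:torusdirect}, respectively \eqref{eq:torusreverse}, holds
for all $E$-valued trigonometric polynomials, then every
$f\in\mathcal S_c\ot E$ satisfies
\[
 \|\nabla^k(-\Delta)^{-k/2}f\|_{1,\infty}\le2K\|f\|_1,
 \quad\text{respectively}\quad
 \|(-\Delta)^{k/2}f\|_{1,\infty}\le K\|\nabla^kf\|_1 .
\]
\end{lem}

\begin{proof}
The inequalities on $\T^n$ do not depend on the normalisation of the
measure, and we use Lebesgue measure on $[-\pi,\pi]^n$. Write
$f(x)=\int\widehat f(\zeta)e^{i\zeta\cdot x}\,d\zeta$ and consider the
trigonometric polynomial
\[
 f_r(x):=\sum_{l\in\Z^n}f(r(x+2\pi l))
 =r^{-n}\sum_{l\in\Z^n}\widehat f(l/r)e^{il\cdot x}.
\]
It satisfies $\|f_r\|_1\le r^{-n}\|f\|_1$. Let
$\psi_r:=(-\Delta)^{-k/2}f_r$, the constant term being omitted. By
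\eqref{eq:torusdirect} and a change of variables,
\[
 s\,\big|\{x\in[-\pi r,\pi r]^n:\|(\nabla^k\psi_r)(x/r)\|>s\}\big|
 \le2K\|f\|_1,\qquad s>0 .
\]
For each $x$, the expression $(\nabla^k\psi_r)(x/r)$ is a Riemann sum
for the Fourier integral defining $\nabla^k(-\Delta)^{-k/2}f(x)$. The
integrand is bounded, compactly supported and continuous away from the
origin, so these sums converge as $r\to\infty$. Fatou's lemma gives the
first inequality.

For the second we apply \eqref{eq:torusreverse} to $r^{-k}f_r$ and
argue in the same way, using that
$\|r^{-k}\nabla^kf_r\|_1\le r^{-n}\|\nabla^kf\|_1$ and that
$r^{-k}((-\Delta)^{k/2}f_r)(x/r)\to(-\Delta)^{k/2}f(x)$.
\end{proof}

Combining the two lemmas with Theorems \ref{thm:direct} and
\ref{thm:reverse}, we obtain the following result.

\begin{thm}\label{thm:euclid}
Let $E$ be a UMD space and let $n\ge1$.
\begin{enumerate}
\item For $k=1,2$ and all $f\in L^1(\R^n;E)$,
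\[
 \|\nabla^k(-\Delta)^{-k/2}f\|_{L^{1,\infty}(\R^n;\g^k(\R^n,E))}
 \le8M_{k,2}(E)\,\|f\|_{L^1(\R^n;E)} .
\]
\item For $k\ge1$ and all $f\in\mathcal S_c\ot E$,
\[
 \|(-\Delta)^{k/2}f\|_{L^{1,\infty}(\R^n;E)}
 \lesssim_{k,E}\|\nabla^kf\|_{L^1(\R^n;\g^k(\R^n,E))} .
\]
\end{enumerate}
\end{thm}

\begin{rem}
For $E=\ell^q$ with $1<q<\infty$, the $\g$-norm is equivalent to a
square function norm, with constants depending only on $q$. If
$\mathcal R_1,\ldots,\mathcal R_n$ are the Riesz transforms on $\R^n$,
the case $k=1$ of part (1) reads
\[
 \Big\|\Big(\sum_m\Big(\sum_{j=1}^n|\mathcal R_jf_m|^2\Big)^{q/2}
   \Big)^{1/q}\Big\|_{1,\infty}
 \lesssim_q\Big\|\Big(\sum_m|f_m|^q\Big)^{1/q}\Big\|_1 .
\]
The theorem applies equally to UMD spaces without a lattice structure,
such as the Schatten classes $S^q$, $1<q<\infty$.
\end{rem}

We finish by showing that the assumption on $E$ cannot be weakened. For
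the implication from (2) to (1) see also \cite{HTV03}.

\begin{thm}\label{thm:characterisation}
Let $H\ne\{0\}$. For a Banach space $E$ the following are equivalent:
\begin{enumerate}
\item $E$ is a UMD space;
\item there is a constant $K$ such that
$\|DF\|_{1,\infty}\le K\|N^{1/2}F\|_1$ for all $F\in\calP(E)$;
\item there is a constant $K$ such that
$\|N^{1/2}F\|_{1,\infty}\le K\|DF\|_1$ for all $F\in\calP(E)$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorems \ref{thm:direct} and \ref{thm:reverse}, (1) implies (2) and
(3). Conversely, (2) and (3) imply \eqref{eq:torusdirect} and
\eqref{eq:torusreverse}, respectively, with $n=k=1$. In this case the
two inequalities are equivalent, as one sees by replacing $\psi$ with
its conjugate function. By Lemma \ref{lem:euclid}, the Hilbert transform
is then bounded from $L^1(\R;E)$ into $L^{1,\infty}(\R;E)$.
Calder\'on--Zygmund extrapolation \cite[Chapter 11]{HNVW3} shows that it
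is bounded on $L^2(\R;E)$, and by Bourgain's theorem \cite{Bo83} this
implies that $E$ is a UMD space.
\end{proof}

\end{document}
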